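\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\hh}{\widehat{h}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}

\title{The Margulis constant of hyperbolic space in large dimension}
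\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a discrete group of isometries of hyperbolic $n$-space. The Margulis lemma provides a constant $\mu_n>0$ such that the elements of $\Gamma$ moving a given point by less than $\mu_n$ generate a virtually abelian group. The lower bounds for $\mu_n$ in the literature decay at least exponentially in $n$, and Belolipetsky has suggested that a polynomial bound should hold. We prove such a bound for all hyperbolic manifolds of finite volume, with or without cusps. For arbitrary discrete groups, with no restriction on torsion, parabolic elements or covolume, we prove that $\mu_n\geq\exp(-C(\log n)^3/\log\log n)$. The proofs go through a quantitative height gap theorem, which we obtain by studying vectors of nearly minimal height.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a discrete subgroup of $\Isom(\Hy^n)$, the isometry group of real hyperbolic space of curvature $-1$. For $x\in\Hy^n$ and $\mu>0$, put
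\[
\Gamma_\mu(x):=\langle \gamma\in\Gamma : d(x,\gamma x)\leq\mu\rangle .
\]
One calls $\mu$ a \emph{Margulis number} for $\Gamma$ if $\Gamma_\mu(x)$ is virtually abelian for every $x$. The Margulis lemma says that some positive number is a Margulis number for all discrete $\Gamma$ at once. The supremum of these numbers is the \emph{Margulis constant} $\mu_n$. It is the scale of the thick--thin decomposition, and it enters most general estimates for the volume and topology of hyperbolic manifolds and orbifolds.

This paper concerns the size of $\mu_n$ as $n\to\infty$. Kapovich showed that $\mu_n\ll n^{-1/2}$, whereas the known lower bounds are exponentially small or worse. In his ICM address, Belolipetsky \cite[\S5]{Bel} singled out the improvement of the lower bound as an important open problem and proposed that it should be polynomial. Our first theorem confirms this for manifolds of finite volume.

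\begin{theorem}\label{thm:manifolds}
There is an absolute constant $C$ with the following property. Let $n\geq3$, and let $\Gamma\leq\Isom(\Hy^n)$ be discrete and torsion-free. If $\Gamma\backslash\Hy^n$ has finite volume, or if $\Gamma$ has no parabolic elements, then $n^{-C}$ is a Margulis number for $\Gamma$.
\end{theorem}

For the constant $\mu_n$ itself we obtain a quasi-polynomial bound.

\begin{theorem}\label{thm:general}
There is an absolute constant $C$ such that, for every $n\geq3$,
\[
\mu_n\geq\exp\Big(-C\,\frac{(\log n)^3}{\log\log n}\Big).
\]
\end{theorem}

This falls short of a polynomial lower bound for $\mu_n$, which we do not prove. It is nevertheless enough to change the shape of the general lower bound for volumes, which was of size $\exp(-n^{2+o(1)})$ \cite{AW}.

\begin{corollary}\label{cor:volume}
There is an absolute constant $C$ such that every hyperbolic orbifold of dimension $n\geq3$ has volume at least $\exp(-Cn(\log n)^3/\log\log n)$.
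\end{corollary}

We also bound from below the growth rate of every finitely generated non-elementary subgroup of $\Isom(\Hy^n)$, discrete or not; see Theorem~\ref{thm:growth}.

\section{History and discussion of results}

Throughout, $C$ and all implied constants are absolute, and $C$ may change from line to line. We write $\cL(n):=(\log n)^3/\log\log n$ for $n\geq 3$. A \emph{generating set} $S$ is always finite, symmetric, and contains $1$, so that $S^\ell$ is the set of words of length at most $\ell$.

\subsection{Margulis numbers}
The classical proof of the Margulis lemma applies the pigeonhole principle in the orthogonal group to find elements with small rotational part. Made explicit, it gives $\mu_n\geq\exp(-Cn^2)$ \cite[p.~107]{BGS}. For manifolds, Kellerhals \cite{Kel} improved this to a bound that is exponentially small in $n$. These results, and Kapovich's upper bound, are presented in \cite[\S5]{Bel}.

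The Margulis lemma is closely tied to uniform exponential growth. Eskin, Mozes and Oh \cite{EMO} proved that non-virtually-solvable linear groups in characteristic zero have uniform exponential growth, and Breuillard and Gelander \cite{BG} strengthened this to a uniform Tits alternative. Breuillard \cite{BreTits} then made the constants depend on the dimension alone. His main tool is the height gap theorem \cite{BreGap}: a finite subset of $\mathrm{GL}_N(\Qb)$ that generates a non-virtually-solvable group has normalized height at least some $\epsilon_N>0$. Chen, Hurtado and Lee \cite{CHL} gave a second proof, by means of almost laws whose known lengths are doubly exponential in $N$. They also record Breuillard's question of whether $\epsilon_N\geq N^{-C}$. In the form in which they are known, these results do not improve on the classical bounds for $\mu_n$.

\subsection{Our approach}
A discrete group generated by elements of very small displacement must grow slowly for a long time. We therefore seek a lower bound for growth. After specializing to algebraic entries, we show that growth is controlled by normalized height with only a polynomial loss. It remains to prove a height gap with good dependence on the dimension $N$ of the matrices.

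Suppose that the height of $S$ is very small. Then there is a height function on $\Qb^N$ that is almost invariant under short words. Take a vector $y$ whose height is close to the infimum, and a short word $g$. The components of $y$ in the generalized eigenspaces of $g$ define a probability measure on the spectrum of $g$. Since no nonzero vector is much lower than $y$, we find that the eigenvalues of $g$ are roots of unity. Testing against $(g^m-1)^3y$, we find moreover that the eigenvalues $\lambda$ occurring in $y$ with $\lambda^m\neq1$ carry a definite proportion of the mass, provided there are any. The cube removes the Jordan block of a parabolic element, so that $m$ may be arbitrarily large. This step is an analogue of the fact, used by Babai and Seress \cite{BS}, that a permutation with cycles of many prime lengths has a nontrivial power of small support.

For a parabolic element of a lattice, this already bounds the period of $y$ by a power of the dimension, and Theorem~\ref{thm:manifolds} follows. In general we must construct a short word whose eigenvalues involve too many primes. For each small prime $p$ we write down a difference of two traces which vanishes unless some eigenvalue has order divisible by a prescribed power of $p$. (Differences of characters with prescribed support are used to detect Frobenius classes in \cite{CLOZ}.) The product of these functions is a nonzero matrix coefficient, so it is nonzero on a word whose length is bounded in terms of the dimension of the representation. We need the primes up to $C\log N$, and this accounts for the factor $\cL(n)$. The use of Galois conjugates of eigenvalues to limit the number of primes is in the tradition of Blichfeldt's work on finite linear groups \cite{Bli}.

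\subsection{Results on heights and growth}
Let $N\geq3$. Let $q$ be the standard symmetric bilinear form of signature $(N-1,1)$, and let $G=\SO(q)$, regarded as an algebraic group. The identity component of $G(\R)$ is $\SO_0(N-1,1)$, the group of orientation-preserving isometries of $\Hy^{N-1}$. The normalized height $\hh(S)$ is recalled in Section~\ref{subsec:heights}.

\begin{definition}
Let $T\geq1$. An isometry is \emph{$T$-admissible} if it is loxodromic, or if it is parabolic and all its eigenvalues are roots of unity of order at most $T$.
\end{definition}

\begin{theorem}\label{thm:gap}
Let $S\subset\SO_0(N-1,1)$ be a generating set, with algebraic entries, of a group acting irreducibly on $\R^N$.
\begin{enumerate}[(a)]
\item If $S$ contains a $T$-admissible element, then $\hh(S)\geq(NT)^{-C}$.
\item In all cases, $\hh(S)\geq\exp(-C\cL(N))$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:height-growth}
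Let $S\subset G(\Qb)$ be a generating set of a Zariski dense subgroup. Then
\[
\log|S^R|\geq R\,N^{-C}\min\{1,\hh(S)\}^2\qquad\text{for all }R\geq1.
\]
\end{theorem}

A group of isometries is \emph{elementary} if it has a finite orbit in $\Hy^n\cup\partial\Hy^n$. A discrete elementary group is virtually abelian \cite[\S5.5]{Rat}.

\begin{theorem}\label{thm:growth}
Let $n\geq3$, and let $S$ be a generating set of a non-elementary subgroup of $\Isom(\Hy^n)$. Then $\log|S^R|\geq R\exp(-C\cL(n))$ for all $R\geq1$.
\end{theorem}

\subsection{Organization of the paper}
Section~\ref{sec:prelim} collects preliminaries. Section~\ref{sec:minimal} studies vectors of nearly minimal height, and Section~\ref{sec:gap} deduces Theorem~\ref{thm:gap}. Section~\ref{sec:growth}, which is independent of these two sections, proves Theorem~\ref{thm:height-growth}. The remaining results are proved in Section~\ref{sec:geometry}.

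\section{Preliminaries on isometries and heights}\label{sec:prelim}

\subsection{Isometries}
We use the hyperboloid model $\Hy^n\subset\R^{n+1}$, in which boundary points are isotropic lines.

\begin{lemma}\label{lem:jordan}
Let $g\in\SO_0(N-1,1)$. Then $(g-1)^3$ vanishes on the generalized eigenspace of $g$ for the eigenvalue $1$, and $g$ is scalar on each of its other generalized eigenspaces.
\end{lemma}
\begin{proof}
Elliptic and loxodromic elements are diagonalizable over $\mathbb{C}$. A parabolic element acts on a horosphere, in suitable coordinates, by $z\mapsto Az+b$ with $A$ orthogonal and $Ab=b\neq0$. Its matrix is the direct sum of a nontrivial unipotent $3\times3$ matrix and the restriction of $A$ to $b^\perp$.
\end{proof}

\begin{lemma}\label{lem:dense}
Let $\Gamma\leq\Isom(\Hy^n)$ be non-elementary, and let $U\subseteq\R^{n+1}$ be the span of its limit set. Then $U$ has signature $(N-1,1)$ for some $N\geq3$, and every finite index subgroup of $\Gamma$ acts irreducibly on $U$.

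Moreover, every subgroup of $\SO_0(N-1,1)$ that is irreducible on $\R^N$ is Zariski dense in $G$.
\end{lemma}
\begin{proof}
The limit set is nonempty and invariant, hence infinite, which gives the claim about the signature. Suppose that a finite index subgroup $\Gamma_0$ preserves a subspace $0\neq U'\subsetneq U$. If $U'$ is degenerate, its radical is a boundary point fixed by $\Gamma_0$, and $\Gamma$ is elementary. Otherwise $U'$ or its orthogonal complement in $U$ meets $\Hy^n$. That subspace contains the limit set of $\Gamma_0$, which is the limit set of $\Gamma$. Both cases are impossible.

An elementary group fixes a point of hyperbolic space or preserves a set of at most two boundary points, so it is reducible. Thus an irreducible subgroup of $\SO_0(N-1,1)$ is non-elementary with $U=\R^N$, and its finite index subgroups are irreducible. The identity component of the real points of its Zariski closure is therefore irreducible. By \cite[Theorem~1.1]{DO}, the only connected Lie subgroup of $\SO_0(N-1,1)$ that is irreducible on $\R^N$ is the whole group.
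\end{proof}

\subsection{Short words}
We need only the linear case of the escape from subvarieties of \cite{EMO}.

\begin{lemma}\label{lem:escape}
Let $S$ be a generating set of a group $\Gamma$.
\begin{enumerate}[(i)]
\item If $\rho$ is a representation of dimension $d$ and $u$ is a vector, then $\rho(S^d)u$ and $\rho(\Gamma)u$ have the same span. In particular, $\rho(S^{d^2})$ and $\rho(\Gamma)$ have the same span.
\item Suppose that $\Gamma\leq G(\Qb)$ is Zariski dense. Given nonzero matrices $x_1,\dots,x_r$ and a nonzero vector $y$ over $\Qb$, there is $w\in S^{N^{2r}}$ with $x_iwy\neq0$ for every $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
The spans of $\rho(S^\ell)u$ increase strictly until they become invariant, which gives (i). For (ii), let $\xi_i$ be a nonzero row of $x_i$. Each function $w\mapsto\xi_i(wy)$ is nonzero on the irreducible variety $G$, so their product is nonzero on $\Gamma$. It is a linear function of $w^{\otimes r}$, and (i) applies.
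\end{proof}

\subsection{Heights}\label{subsec:heights}
Let $K$ be a number field and let $S\subset G(K)$ be a generating set of a group $\Gamma$. For a place $v$ of $K$, put $d_v=[K_v:\Q_v]/[K:\Q]$, and let $|\cdot|_v$ be the absolute value on $\overline{K}_v$ extending the usual one on $\Q_v$. A basis of $\overline{K}_v^N$ determines a norm $\|\cdot\|_v$, namely the Hermitian norm if $v$ is archimedean and the maximum norm otherwise. We use the same symbol for operator norms. Following \cite{BreGap}, set
\[
r_v:=\inf_{\ell\geq1}\frac1\ell\log\max_{w\in S^\ell}\|w\|_v,\qquad \hh(S):=\sum_v d_vr_v .
\]
The infimum is also a limit, so $r_v\geq0$ does not depend on the basis. The quantity $e_v:=\log\max_{s\in S}\|s\|_v\geq r_v$ does. We always use the standard basis at all but finitely many places, so that $e_v=0$ for almost all $v$, and we put
\[
\epsilon:=\sum_vd_ve_v .
\]
Comparisons of the following kind appear in \cite[\S2]{BreGap}. Our proof uses the norm of Rota and Strang and John's ellipsoid.

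\begin{lemma}\label{lem:norms}
For any $\eta>0$, the bases can be chosen so that $\epsilon\ll (N\hh(S))^{1/2}+N\hh(S)+\eta$.
\end{lemma}
\begin{proof}
Keep the standard basis at the finite places where $S$ is integral. At any other place, fix $r>r_v$ close to $r_v$.

If $v$ is finite, we may assume that $r=\log|c|_v$ with $c\in\overline{K}_v$. Over the integers of $K_v(c)$, the columns of the matrices $c^{-\ell}w$, for $\ell\geq0$ and $w\in S^\ell$, generate a bounded module. It is a lattice stable under $c^{-1}S$, and in a basis of this lattice we have $e_v\leq r$.

If $v$ is archimedean, let $B$ be the unit ball of the norm $u\mapsto\sup_{\ell\geq0}e^{-\ell r}\max_{w\in S^\ell}\|wu\|_v$. Then $e^{-r}sB\subseteq B$ for $s\in S$. Choose the basis so that the Hermitian unit ball $E$ has maximal volume among the Hermitian ellipsoids inside $B$. The positive matrix $A=e^{-r}(ss^*)^{1/2}$ maps $E$ into $B$, and by convexity so does $(1+A)/2$. Hence $\det((1+A)/2)\leq1$. If $e^{t_1},\dots,e^{t_N}$ are the eigenvalues of $A$, then $\sum t_i=-Nr$, so this reads $\prod\cosh(t_i/2)\leq e^{Nr/2}$. Thus $e_v\ll(Nr)^{1/2}+Nr$. Now sum over $v$, using Cauchy--Schwarz and $\sum_{v\mid\infty}d_v=1$.
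\end{proof}

Fix a choice of bases. To treat objects defined over a finite extension $K'/K$, we consider pairs consisting of a place $v$ and a $K$-embedding $K'\to\overline{K}_v$, and give each pair the weight $d_v/[K':K]$. We continue to call these pairs places and to denote them by $v$. We write $\int$ for the weighted sum, and $\int_\infty$ and $\int_{\mathrm{fin}}$ for its archimedean and finite parts. These sums are unchanged when $K'$ is enlarged, which we do without comment. The archimedean places have total mass $1$, and the product formula reads $\int\log|\alpha|_v=0$. For a nonzero scalar $\alpha$ and a nonzero vector $y$ over $\Qb$, and for $g\in\Gamma$, put
\[
h(\alpha):=\int\log^+|\alpha|_v,\qquad h(y):=\int\log\|y\|_v,\qquad \epsilon(g):=\int a_v(g),
\]
where $a_v(g):=\log\max\{\|g\|_v,\|g^{-1}\|_v\}\geq0$. The function $h(y)$ is bounded below, since it differs from the usual projective height by a bounded amount. We have $h(gy)\leq h(y)+\epsilon(g)$, and $\epsilon(g)\leq\ell\epsilon$ for $g\in S^\ell$.

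Finally, a number of small height is rarely close to $1$. The argument is classical; compare \cite{Amo}.

\begin{lemma}\label{lem:vandermonde}
Let $t\geq2$ be an integer. Put $\delta_v=1/(4t)$ if $v$ is archimedean and $\delta_v=1$ otherwise. If $\alpha\in\Qb^\times$ is not a root of unity of order less than $t$, then
\[
\int\log^+\frac{\delta_v}{|1-\alpha|_v}\leq\frac{\log t}{t-1}+4t\,h(\alpha).
\]
The same bound holds for $\int_\infty$ whenever $\alpha\neq1$.
\end{lemma}
\begin{proof}
Let $F=\prod_{0\leq i<j<t}(\alpha^j-\alpha^i)=\det(\alpha^{ij})_{0\leq i,j<t}$, which is nonzero. By Hadamard's inequality, $|F|_v\leq t^{t/2}\max\{1,|\alpha|_v\}^{t^3}$, and the factor $t^{t/2}$ may be omitted at finite places. If $|1-\alpha|_v<\delta_v$, then each factor of $F$ has absolute value at most $|1-\alpha|_v/\delta_v$. The product formula now gives
\[
0\leq\frac t2\log t+t^3h(\alpha)-\binom t2\int\log^+\frac{\delta_v}{|1-\alpha|_v},
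\]
and the first claim follows. If $\alpha\neq1$ is a root of unity of order less than $t$, then $|1-\alpha|_v\geq4/t$ at every archimedean place.
\end{proof}

\section{Vectors of nearly minimal height}\label{sec:minimal}

In this section and the next, $S$ is as in Theorem~\ref{thm:gap}, so that $\Gamma=\langle S\rangle$ is Zariski dense by Lemma~\ref{lem:dense}. We fix any choice of bases as in Section~\ref{subsec:heights}. Let $C_0$ be a sufficiently large absolute integer, and set
\[
t:=C_0N^4,\qquad\epsilon_0:=t^{-10}.
\]
Let $h_{\min}$ be the infimum of $h$ on the nonzero vectors of $\Qb^N$. We call $y$ \emph{nearly minimal} if $h(y)\leq h_{\min}+1/50$. Applying Lemma~\ref{lem:escape}(ii) to a vector of height at most $h_{\min}+1/100$ gives the following.

\begin{lemma}\label{lem:generic}
If $N^{2r}\epsilon\leq1/100$, then for any nonzero matrices $x_1,\dots,x_r$ over $\Qb$ there is a nearly minimal vector $y$ with $x_iy\neq0$ for all $i$.
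\end{lemma}

For $g\in\Gamma$, let $Z$ be its set of eigenvalues, and let $P_\lambda$ be the projection to the generalized eigenspace of $\lambda\in Z$ along the others. At most archimedean places these projections are almost orthogonal. We use this in the following form.

\begin{lemma}\label{lem:spectral}
Let $g\in\Gamma$ satisfy $\epsilon(g)\leq\epsilon_0$, and let $y\in\Qb^N$ be nonzero. There is a probability measure $\nu$ on $Z$ with the following property. Let $Z'\subseteq Z$ and $1\leq c\leq8$ satisfy $c^2\nu(Z')\leq1/2$, and let $\phi\colon Z'\to\Qb$ satisfy $|\phi(\lambda)|_v\leq c$ at all archimedean places. If $y':=\sum_{\lambda\in Z'}\phi(\lambda)P_\lambda y$ is nonzero, then
\[
\int_\infty\log\frac{\|y'\|_v}{\|y\|_v}\leq-\frac14 .
\]
\end{lemma}
\begin{proof}
Write $a_v=a_v(g)$ and $\delta=1/(4t)$. For archimedean $v$, put
\[
b_v:=\sum_{\substack{\lambda,\lambda'\in Z\\ \lambda\neq\lambda'}}\log^+\frac{\delta}{|1-\lambda/\lambda'|_v}.
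\]
Since $h(\lambda/\lambda')\leq2\epsilon_0$, Lemma~\ref{lem:vandermonde} gives $\int_\infty b_v\ll N^2(\log t)/t$. Distinct eigenvalues satisfy $|\lambda-\lambda'|_v\geq\delta e^{-a_v-b_v}$. Call $v$ \emph{good} if $a_v\leq t^{-8}$ and $b_v\leq\log2$, and \emph{bad} otherwise. By Markov's inequality, the bad places have mass $O(N^2(\log t)/t)$.

At any archimedean place, write $P_\lambda=\frac1{2\pi i}\oint(z-g)^{-1}dz$, integrating over the circle about $\lambda$ of radius $\rho=\delta e^{-a_v-b_v}/2$. On this circle we have $|\det(z-g)|\geq\rho^N$ and $\|z-g\|_v\leq3e^{a_v}$. Hence $\|P_\lambda\|_v\leq(3e^{a_v}/\rho)^N$, and so
\[
\log(\|y'\|_v/\|y\|_v)\leq CN(\log t+a_v+b_v).
\]
The bad places therefore contribute at most $O(N^3(\log t)^2/t)$, which is less than $1/100$ when $C_0$ is large.

At a good place, triangularize $g$ in an orthonormal basis, say $g=D+U$ with $D$ diagonal and $U$ strictly upper triangular. Comparing Hilbert--Schmidt norms gives
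\[
\|U\|_v^2\leq N(e^{2a_v}-e^{-2a_v})\ll Nt^{-8}.
\]
Let $\Pi_\lambda$ be the spectral projections of $D$, which are orthogonal. Distinct eigenvalues are at least $1/(9t)$ apart. On the circle of radius $1/(20t)$ about $\lambda$ we therefore have $\|(z-D)^{-1}\|_v\leq20t$, and the resolvent identity gives $\|P_\lambda-\Pi_\lambda\|_v\ll t\|U\|_v\ll N^{1/2}t^{-3}$. Put $\nu_v(\lambda)=\|\Pi_\lambda y\|_v^2/\|y\|_v^2$. This is a probability measure on $Z$, and
\[
\|y'\|_v/\|y\|_v\leq c\,\nu_v(Z')^{1/2}+1/100 .
\]
Let $\nu$ be the average of $\nu_v$ over the good places, which have mass at least $0.99$. By Jensen's inequality, they contribute at most $0.99\log(2^{-1/2}+1/100)<-0.3$.
\end{proof}

\begin{proposition}\label{prop:roots}
If $\epsilon\leq\epsilon_0$ and $g\in\Gamma$ satisfies $\epsilon(g)\leq\epsilon_0$, then every eigenvalue of $g$ is a root of unity.
\end{proposition}
\begin{proof}
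Suppose that $\lambda_0\in Z$ is not a root of unity. Let $Z_1$ consist of those $\lambda\in Z$ for which $\lambda/\lambda_0$ is a root of unity, and let $Z_2=Z\setminus Z_1$. Since $g$ is orthogonal, $\lambda_0^{-1}\in Z_2$. Put $E_i=\sum_{\lambda\in Z_i}P_\lambda$. By Lemma~\ref{lem:generic}, there is a nearly minimal $y$ with $E_1y\neq0$ and $E_2y\neq0$.

Factor the characteristic polynomial of $g$ as $F_1F_2$, where $F_i$ is monic with roots in $Z_i$. Then $A=F_1(g)+F_2(g)$ is invertible and $E_i=F_{3-i}(g)A^{-1}$. At a finite place we have $\|F_i(g)\|_v\leq e^{Na_v(g)}$, and hence
\[
\log\|E_i\|_v\leq N^2a_v(g)-\log|\det A|_v .
\]
Up to sign, $\det A$ is a product of at most $N^2$ differences $\lambda-\lambda'$ with $\lambda\in Z_1$ and $\lambda'\in Z_2$. None of the ratios $\lambda/\lambda'$ is a root of unity, so Lemma~\ref{lem:vandermonde} gives
\[
\int_{\mathrm{fin}}\log\|E_i\|_v\leq CN^2\Big(\frac{\log t}{t}+t\epsilon_0\Big)\leq\frac1{100}.
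\]
Choose $i$ with $\nu(Z_i)\leq1/2$. Lemma~\ref{lem:spectral} with $c=1$ yields $h(E_iy)\leq h(y)-\frac14+\frac1{100}<h_{\min}$, a contradiction.
\end{proof}

The next proposition is the key step. Note that there is no restriction on the size of $m$.

\begin{proposition}\label{prop:mass}
Let $g\in\Gamma$ satisfy $\epsilon(g)\leq\epsilon_0$, and suppose that its eigenvalues are roots of unity. Let $y$ be nearly minimal, and let $\nu$ be as in Lemma~\ref{lem:spectral}. For every integer $m\geq1$, the set
\[
Z(y,m):=\{\lambda\in Z: P_\lambda y\neq0,\ \lambda^m\neq1\}
\]
is either empty or satisfies $\nu(Z(y,m))>1/128$.
\end{proposition}
\begin{proof}
Suppose that the set is nonempty and has mass at most $1/128$. By Lemma~\ref{lem:jordan},
\[
y':=(g^m-1)^3y=\sum_{\lambda\in Z(y,m)}(\lambda^m-1)^3P_\lambda y\neq0 .
\]
Lemma~\ref{lem:spectral} applies to $y'$ with $c=8$. The characteristic polynomial of $g$ is monic with algebraic integer coefficients. Reducing $(X^m-1)^3$ modulo this polynomial, we obtain $y'=F(g)y$, where $F$ has degree less than $N$ and algebraic integer coefficients. Thus $\|y'\|_v\leq e^{Na_v(g)}\|y\|_v$ at every finite place. Altogether $h(y')\leq h(y)-\frac14+N\epsilon_0<h_{\min}$, a contradiction.
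\end{proof}

\begin{lemma}\label{lem:unipotent}
Let $u\in\Gamma$ satisfy $\epsilon(u)\leq1/(100N)$. If $y$ is nearly minimal and $(u-1)^Ny=0$, then $uy=y$.
\end{lemma}
\begin{proof}
Restrict $u$ to its generalized eigenspace for $1$, and write $a_v=a_v(u)$. At an archimedean place, triangularizing gives $\|u-1\|_v^2\leq N(e^{2a_v}-1)\leq2Na_ve^{2a_v}$ on this space. At a finite place, $\|u-1\|_v\leq e^{a_v}$. If $uy\neq y$, then Jensen's inequality gives
\[
h(uy-y)\leq h(y)+\tfrac12\log(2N\epsilon(u))+\epsilon(u)<h(y)-1<h_{\min}. \qedhere
\]
\end{proof}

\section{The height gap}\label{sec:gap}

By Lemma~\ref{lem:norms}, it suffices to prove the bounds of Theorem~\ref{thm:gap} with $\epsilon$ in place of $\hh(S)$, for every choice of bases.

\subsection{Admissible elements, and the proof of Theorem~\ref{thm:gap}(a)}
Let $g\in S$ be $T$-admissible, and suppose that
\[
\epsilon\leq\min\{\epsilon_0,\ (100NT^{128})^{-1}\}.
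\]
By Proposition~\ref{prop:roots}, $g$ is not loxodromic. It is therefore parabolic, and $(g-1)P_1\neq0$. By Lemma~\ref{lem:generic}, there is a nearly minimal $y$ with $(g-1)P_1y\neq0$.

Let $M$ be the least common multiple of the orders of the eigenvalues $\lambda$ with $P_\lambda y\neq0$. If $p^a\,\|\,M$, then $Z(y,M/p)$ consists of those among them whose order is divisible by $p^a$, and it is nonempty. Proposition~\ref{prop:mass} gives
\[
\frac{\log M}{128}\leq\sum_{p^a\|M}\nu(Z(y,M/p))\log p^a\leq\sum_{\lambda\in Z}\nu(\lambda)\log\operatorname{ord}(\lambda)\leq\log T .
\]
Hence $M\leq T^{128}$, and Lemma~\ref{lem:unipotent} applies to $u=g^M$. It shows that $g^M$ fixes $y$, and so fixes $P_1y$. Since $g$ is unipotent on the image of $P_1$, it follows that $gP_1y=P_1y$. This contradicts the choice of $y$. \qed

\subsection{Words whose eigenvalues involve many primes}
Let $k$ be the field generated over $\Q$ by the traces $\tr(\gamma^2)$, for $\gamma\in\Gamma$. By Newton's identities, the characteristic polynomial of each $\gamma^2$ has coefficients in $k$.

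\begin{lemma}\label{lem:abelian}
If $3N^2\epsilon\leq\epsilon_0$, then $k$ is contained in a cyclotomic field.
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:roots}, the traces of the elements of $S^{3N^2}$ lie in a cyclotomic field $k'$. By Burnside's theorem and Lemma~\ref{lem:escape}, the matrix algebra has a basis $g_1=1,g_2,\dots,g_{N^2}$ contained in $S^{N^2}$. For $s\in S$, the coordinates $c_l$ of $sg_i$ in this basis are determined by the equations $\tr(sg_ig_j)=\sum_lc_l\tr(g_lg_j)$, so they lie in $k'$. The $k'$-span of the $g_i$ therefore contains $\Gamma$, and all traces lie in $k'$.
\end{proof}

Assume from now on the hypothesis of Lemma~\ref{lem:abelian}, and let $f$ be the least positive integer with $k\subseteq\Q(\zeta_f)$. We have no control over $f$, so we measure orders relative to it. For an odd prime $p$, write $p^{j}\,\|\,f$ with $j=j(p)\geq0$. Call a root of unity \emph{$p$-deep} if its order is divisible by $p^{j(p)+1}$.

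\begin{proposition}\label{prop:deep}
Let $\cP$ be a finite nonempty set of odd primes. There is a word $\gamma$ of length at most $N^{6\sum_{p\in\cP}p}$ such that, if the eigenvalues of $\gamma^2$ are roots of unity, then $\gamma^2$ has a $p$-deep eigenvalue for every $p\in\cP$.
\end{proposition}
\begin{proof}
For each $p\in\cP$ we choose $\sigma_p\in\mathrm{Gal}(\Qb/\Q)$ and a function $\Phi_p$ on $\Gamma$.

If $j(p)=0$, let $\sigma_p$ raise every root of unity of order prime to $p$ to the $p$-th power, and put
\[
\Phi_p(\gamma):=\sigma_p\tr(\gamma^2)-\tr(\gamma^{2p}).
\]
If $j(p)\geq1$, then $k\not\subseteq\Q(\zeta_{f/p})$. We may therefore choose $\sigma_p$ to act nontrivially on $k$ while fixing every root of unity whose order is not divisible by $p^{j(p)}$. Put
\[
\Phi_p(\gamma):=\sigma_p\tr(\gamma^{2p})-\tr(\gamma^{2p}).
\]
In both cases, $\Phi_p(\gamma)=0$ if the eigenvalues of $\gamma^2$ are roots of unity and none is $p$-deep. It remains to find a short word on which $\Phi=\prod_{p\in\cP}\Phi_p$ does not vanish.

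Let $H$ be the Zariski closure of the image of $\Gamma$ under $\gamma\mapsto(\gamma,(\sigma_p\gamma)_{p\in\cP})$ in $G\times G^{\cP}$. Write its elements as $x=(x_0,(x_p)_p)$. Each $\Phi_p$ extends to the regular function $\tr(x_p^2)-\tr(x_0^{2p})$ or $\tr(x_p^{2p})-\tr(x_0^{2p})$. The Lie algebra $\mathfrak h$ of $H$ surjects onto every simple factor of the Lie algebra of $G\times G^{\cP}$. By Goursat's lemma, these factors are partitioned into blocks of isomorphic algebras, and $\mathfrak h$ is the sum of one diagonal copy for each block. An element $x\in H$ acts on every simple factor by an inner automorphism. As it normalizes $\mathfrak h$, these automorphisms correspond to one another within each block. Hence $x$ has the same adjoint action as an element of the identity component $H^\circ$, and the two differ by a sign in each coordinate.

We claim that no $\Phi_p$ vanishes identically on $H^\circ$. Suppose first that this fails for some $p$ with $j(p)\geq1$. The $p$-th power map of $H^\circ$ is dominant, so $\tr(x_p^2)=\tr(x_0^2)$ on $H^\circ$. By the previous paragraph this holds on all of $H$. Then $\sigma_p$ is trivial on $k$, contrary to its choice.

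Suppose next that it fails for some $p$ with $j(p)=0$. Since $\mathfrak h$ is semisimple, there is a homomorphism $\mathrm{SL}_2\to H^\circ$ whose coordinate $x_0$ is nontrivial. Restrict the identity $\tr(x_p^2)=\tr(x_0^{2p})$ to the diagonal torus. It says that the weights of the representation $x_p$ of $\mathrm{SL}_2$ are $p$ times those of $x_0$. They are thus divisible by $p\geq3$ and not all zero. This is impossible, since every nontrivial representation of $\mathrm{SL}_2$ has $1$ or $2$ as a weight. The claim follows.

As $H^\circ$ is irreducible, $\Phi$ is nonzero on $H^\circ$, and therefore on $\Gamma$. The trace of $\gamma^{i}$ is the trace of $\gamma^{\otimes i}$ composed with a cyclic permutation of the factors. Thus $\Phi(\gamma)$ is a linear function of
\[
\bigotimes_{p\in\cP}\big(\gamma^{\otimes2p}\oplus(\sigma_p\gamma)^{\otimes2p}\oplus(\sigma_p\gamma)^{\otimes2}\big),
\]
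a representation of dimension at most $N^{3\sum p}$. Lemma~\ref{lem:escape}(i) completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:gap}(b)}
Let $\cP$ be the set of odd primes up to a large constant times $\log N$. By Chebyshev's estimates,
\begin{equation}\label{eq:primes}
\sum_{p\in\cP}\log(p-1)>128\log N\qquad\text{and}\qquad\sum_{p\in\cP}p\ll\frac{(\log N)^2}{\log\log N}.
\end{equation}
Put $\ell=2N^{6\sum p}$, so that $\ell\leq\exp(C\cL(N))$, and suppose that $\ell\epsilon\leq\epsilon_0$. Then Lemma~\ref{lem:abelian} applies. Let $\gamma$ be given by Proposition~\ref{prop:deep}, and set $g=\gamma^2\in S^\ell$. By Proposition~\ref{prop:roots}, the eigenvalues of $g$ are roots of unity, so $g$ has a $p$-deep eigenvalue $\lambda_p$ for every $p\in\cP$. By Lemma~\ref{lem:generic}, there is a nearly minimal $y$ with $P_{\lambda_p}y\neq0$ for all $p\in\cP$.

Let $M$ be the least common multiple of the orders of the eigenvalues of $g$, and let $m_p$ be $p^{j(p)}$ times the part of $M$ prime to $p$. An eigenvalue $\lambda$ is $p$-deep exactly when $\lambda^{m_p}\neq1$. Since $\lambda_p\in Z(y,m_p)$, Proposition~\ref{prop:mass} shows that the $p$-deep eigenvalues have $\nu$-mass greater than $1/128$.

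On the other hand, each eigenvalue $\lambda$ has degree at most $N$ over $k$, and hence over $\Q(\zeta_f)$. Writing $\varphi$ for Euler's function, we get
\[
N\geq\frac{\varphi(\operatorname{lcm}(f,\operatorname{ord}\lambda))}{\varphi(f)}\geq\prod_{\substack{p\in\cP\\ \lambda\text{ is $p$-deep}}}(p-1).
\]
Taking logarithms and averaging with respect to $\nu$ gives $\log N\geq\frac1{128}\sum_{p\in\cP}\log(p-1)$. This contradicts \eqref{eq:primes}. Hence $\epsilon>\epsilon_0/\ell\geq\exp(-C\cL(N))$. \qed

\section{From heights to growth}\label{sec:growth}

We now prove Theorem~\ref{thm:height-growth}. As in \cite{BreTits}, the product formula selects a place at which the group is quantitatively irreducible and has an expanding element. We avoid the passage to exterior powers, whose dimension may be exponential in $N$. In its place we use a finite version of Furstenberg's argument against invariant measures on projective space \cite{Fur}, which needs only the symmetric square.

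\subsection{Choosing a place}
We may assume that $\hh(S)>0$. By Lemma~\ref{lem:norms}, choose bases with $\epsilon\ll N\hh(S)+1$. Let $V$ be the standard representation of $G$, let $\Sigma\subset V\otimes V$ be the space of symmetric tensors, and let $W$ be the kernel of $q$ on $\Sigma$. We give $\Sigma$ and $W$ the norms inherited from the tensor basis of $V\otimes V$. Both $V$ and $W$ are absolutely irreducible representations of $\Gamma=\langle S\rangle$.

For $\pi\in\{V,W\}$, Burnside's theorem and Lemma~\ref{lem:escape} give words $g_i\in S^{N^4}$ whose images form a basis of $\operatorname{End}(\pi)$. Put $\Delta_\pi=\det(\tr\pi(g_ig_j))\in K^\times$. Let $\Omega$ be the set of all these words, so that $|\Omega|\leq2N^4$. Let $\iota_v$ be $1$ if $v$ is archimedean and $0$ otherwise, and set
\[
\theta_v:=e_v+\iota_v+\big|\log|2|_v\big|+\big|\log|\Delta_V|_v\big|+\big|\log|\Delta_W|_v\big| .
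\]
Expanding the determinants gives $\log^+|\Delta_\pi|_v\leq N^{C}(e_v+\iota_v)$. By the product formula, it follows that $\sum d_v\theta_v\leq N^C(1+\hh(S))$. Hence there is a place $v$ of $K$ with
\begin{equation}\label{eq:place}
0<r_v\leq\theta_v\leq Ar_v,\qquad\text{where }A:=N^C/\min\{1,\hh(S)\}.
\end{equation}
Fix this place, work over $\overline{K}_v$, and drop the subscript $v$. We write $X\lesssim Y$ if $X\leq\exp(N^C\theta)\,Y$. If $v$ is archimedean, then $\theta\geq1$, so this notation absorbs the constants arising from the triangle inequality. If $v$ is finite, no such constants arise.

Let $x\in\operatorname{End}(\pi)$, and write $x=\sum c_i\pi(g_i)$. Taking traces against each $\pi(g_j)$ and applying Cramer's rule gives
\begin{equation}\label{eq:cramer}
|c_i|\lesssim\max_{g\in\Omega}|\tr(x\pi(g))|\lesssim\|x\| .
\end{equation}
Any nonzero vector $u$ can be sent to any other vector $u'$ by an operator of rank at most one and norm $\|u'\|/\|u\|$. It follows from \eqref{eq:cramer} that, for every linear form $\phi$ on $\pi$,
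\begin{equation}\label{eq:irreducible}
\|\phi\|\,\|u\|\lesssim\max_{g\in\Omega}|\phi(gu)| .
\end{equation}

\begin{lemma}\label{lem:two-forms}
For all linear forms $\xi,\xi'$ on $V$ and every isotropic $x\in V$,
\[
\|\xi\|\,\|\xi'\|\,\|x\|^2\lesssim\max_{g\in\Omega}|\xi(gx)\xi'(gx)| .
\]
\end{lemma}
\begin{proof}
Normalize so that $\|\xi\|=\|\xi'\|=\|x\|=1$, and let $\beta$ be the maximum on the right. Put $\phi=\xi\otimes\xi'$. Since $x\otimes x\in W$, \eqref{eq:irreducible} shows that $\phi$ has norm $\lesssim\beta$ on $W$. Choose a unit vector $\tau\in\Sigma$ maximizing $|q(\tau)|$, and put $c=\phi(\tau)/q(\tau)$. For $s\in\Sigma$, the vector $s-(q(s)/q(\tau))\tau$ lies in $W$ and has norm $\lesssim\|s\|$. Therefore
\begin{equation}\label{eq:close}
|\phi(s)-c\,q(s)|\lesssim\beta\|s\|\qquad(s\in\Sigma).
\end{equation}
As $N\geq3$, there is a unit vector $u$ with $\xi(u)=\xi'(u)=0$. Taking $s=u\otimes z+z\otimes u$ gives $|c\,q(u,z)|\lesssim\beta\|z\|$ for all $z\in V$. Since $q(gu,z)=q(u,g^{-1}z)$, the same bound holds with $gu$ in place of $u$, for $g\in\Omega$. By \eqref{eq:irreducible} applied to the form $c\,q(\cdot,z)$, we get $|c\,q(z,z)|\lesssim\beta\|z\|^2$. Now \eqref{eq:close} with $s=z\otimes z$ gives
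\[
|\xi(z)\xi'(z)|\lesssim\beta\|z\|^2\qquad(z\in V).
\]
Take unit vectors $z_1,z_2$ with $|\xi(z_1)|=|\xi'(z_2)|=1$. One of $z=z_1$, $z_2$, $z_1+z_2$ satisfies $1\lesssim|\xi(z)\xi'(z)|$, and so $1\lesssim\beta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:height-growth}}
For every $\ell$ there is $w\in S^\ell$ with $\|w\|\geq e^{\ell r_v}$. By \eqref{eq:cramer}, we have $\|w\|\lesssim\max_{g\in\Omega}|\tr(wg)|$. In view of \eqref{eq:place}, there are thus an integer $L_0\leq N^CA$ and an element $a\in S^{L_0}$ having an eigenvalue of absolute value at least $e^\theta$.

Since $\det a=1$, two consecutive absolute values of eigenvalues of $a$ have ratio at least $e^{\theta/N}$. Let $V=V_+\oplus V_-$ be the resulting decomposition into sums of generalized eigenspaces, with the larger eigenvalues on $V_+$. Let $P_\pm$ be the projections. For $x\neq0$, put
\[
\kappa(x):=\|P_+x\|/\|P_-x\|\in[0,\infty].
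\]

Let $b$ be an operator in dimension at most $N$ whose eigenvalues have absolute value at most $1$, and suppose that $\|b\|\leq B$ with $B\geq1$. Newton interpolation of $X^m$ at the eigenvalues gives $\|b^m\|\leq\sum_{i<N}\binom mi(2B)^i\leq(2mB)^N$ if $v$ is archimedean, and $\|b^m\|\leq B^N$ if $v$ is finite. Apply this to $a$ on $V_-$ and to $a^{-1}$ on $V_+$, each divided by its largest eigenvalue, with $B=e^{2L_0\theta}$. We obtain
\begin{equation}\label{eq:drift}
\kappa(a^mx)\geq\kappa(x)\exp\big(\theta\,(m/N-2N\log2m-4NL_0)\big)\qquad(m\geq1).
\end{equation}

There are linear forms $\xi_\pm$ of norm at least $1$ with $|\xi_\pm(z)|\leq\|P_\pm z\|$ for all $z$. By Lemma~\ref{lem:two-forms}, for every isotropic $x\neq0$ there is $g\in\Omega$ such that $z=gx$ satisfies $\|z\|^2\lesssim\|P_+z\|\|P_-z\|$. If $\kappa(z)<e^{-\theta}$, then $\|P_-z\|\lesssim\|z\|$, and hence $1\lesssim\kappa(z)$. The same reasoning applies to $1/\kappa(z)$. Thus, for a suitable absolute constant $C_1$, the set
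\[
Y:=\{z\neq0:|\log\kappa(z)|\leq N^{C_1}\theta\}
\]
meets $\Omega x$ for every isotropic $x\neq0$. By \eqref{eq:drift}, there is an integer $m_0\leq N^CA$ such that $a^mY\cap Y=\emptyset$ for all $m\geq m_0$. The sets $a^{im_0}Y$, for $i\geq0$, are then pairwise disjoint.

Fix an isotropic vector $x_0\neq0$, and let $F\subset\Gamma$ be finite. For some $g\in\Omega$, the set $F'=\{\gamma\in gF:\gamma x_0\in Y\}$ has at least $|F|/|\Omega|$ elements. The sets $a^{im_0}F'$ with $0\leq i<2|\Omega|$ are disjoint. Therefore
\[
|S^LF|\geq2|F|,\qquad\text{where }L:=2|\Omega|m_0L_0+N^4\leq N^CA^2 .
\]
It follows that $|S^R|^L\geq|S^{RL}|\geq2^R$ for all $R\geq1$, which proves the theorem. \qed

\section{Results for groups of isometries}\label{sec:geometry}

\subsection{Specialization, and the proof of Theorem~\ref{thm:growth}}
We first remove the assumption that the entries are algebraic.

\begin{proposition}\label{prop:growth}
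Let $S\subset\SO_0(N-1,1)$ be a generating set of an irreducible group. Then $\log|S^R|\geq R/Q$ for all $R\geq1$, where $Q=\exp(C\cL(N))$. If $S$ contains a $T$-admissible element, one may take $Q=(NT)^C$.
\end{proposition}
\begin{proof}
Regard $S$ as a tuple of matrices. Let $X$ be the variety defined by all polynomial equations with real algebraic coefficients that this tuple satisfies. By the Tarski--Seidenberg principle, the points with real algebraic coordinates are dense in $X(\R)$. Let $S_1$ be such a point close to $S$. It lies in $\SO_0(N-1,1)$ and satisfies every group relation satisfied by $S$, so $|S_1^R|\leq|S^R|$.

Irreducibility is an open condition, by compactness of the Grassmannians, and so is being loxodromic. Suppose that $g\in S$ is parabolic and $T$-admissible, and let $M$ be a common multiple of the orders of its eigenvalues. The corresponding element $g_1\in S_1$ has the same characteristic polynomial, and $g_1^M\neq1$ if $S_1$ is close enough to $S$. Thus $g_1$ is also parabolic and $T$-admissible. Now apply Theorems~\ref{thm:gap} and~\ref{thm:height-growth} to $S_1$.
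\end{proof}

Let $S\subset\Isom(\Hy^n)$ be a generating set of a non-elementary group, and let $U$ and $N\leq n+1$ be as in Lemma~\ref{lem:dense}. The elements having determinant $1$ on $U$ form a subgroup of index at most $2$, which is generated by its intersection with $S^3$. Let $S'$ be the set of restrictions to $U$ of the elements of this intersection. By Lemma~\ref{lem:dense}, $S'$ is a generating set of an irreducible subgroup of $\SO_0(N-1,1)$.

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
We have $|S^R|^3\geq|S^{3R}|\geq|(S')^R|$ and $\cL(N)\ll\cL(n)$, so the theorem follows from Proposition~\ref{prop:growth}.
\end{proof}

\subsection{Discrete groups, and the proofs of Theorems~\ref{thm:manifolds} and~\ref{thm:general}}
Discreteness enters through the commutator argument of Zassenhaus.

\begin{lemma}\label{lem:packing}
Let $S\subset\SO_0(N-1,1)$ be a generating set of a discrete irreducible group $\Gamma$. Suppose that $\log|S^R|\geq R/Q$ for all $R\geq1$, where $Q\geq1$. Then for every $x\in\Hy^{N-1}$,
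\[
\max_{s\in S}d(x,sx)>\frac1{80N^2Q}.
\]
\end{lemma}
\begin{proof}
Conjugate so that $x$ is the standard base point. The Euclidean operator norm then satisfies $\|g\|=\|g^{-1}\|=e^{d(x,gx)}$. Put $R=\lceil7N^2Q\rceil$. If the conclusion fails, every element of $S^R$ has norm at most $e^{1/10}$.

We claim that $\|\gamma-1\|\geq1/20$ for all $\gamma\in\Gamma\setminus\{1\}$. If not, then by discreteness some $\gamma\neq1$ minimizes $\eta=\|\gamma-1\|$, and $\eta<1/20$. For $w\in S^{N^2}$, the conjugate $\gamma'=w\gamma w^{-1}$ satisfies $\|\gamma'-1\|\leq2\eta$, so
\[
\|\gamma\gamma'\gamma^{-1}\gamma'^{-1}-1\|\leq\frac{4\eta^2}{(1-\eta)(1-2\eta)}<\eta .
\]
Thus $\gamma$ commutes with $\gamma'$. By Lemma~\ref{lem:escape}(i), these conjugates span the same space as all the $\Gamma$-conjugates of $\gamma$. By Zariski density, $\gamma$ then commutes with all its $G$-conjugates. It therefore lies in an abelian normal subgroup of the connected semisimple group $G$, so $\gamma=\pm1$. This contradiction proves the claim.

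The elements of $S^R$ thus lie in the ball of radius $2$ in a normed space of dimension $N^2$, and they are at least $1/40$ apart. Comparing volumes gives $|S^R|\leq161^{N^2}<e^{7N^2}\leq e^{R/Q}$, contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $\Gamma$ be discrete, and suppose that $\Gamma_\mu(x)$ is not virtually abelian. Then $S=\{\gamma\in\Gamma:d(x,\gamma x)\leq\mu\}$ is a generating set of a non-elementary group. Form $U$ and $S'$ as above. Since $U^\perp$ is positive definite, restriction to $U$ has compact kernel on the stabilizer of $U$, and so $\langle S'\rangle$ is discrete. The nearest point projection to $\Hy^n\cap U$ is equivariant and does not increase distances. Hence the elements of $S'$ move the projection of $x$ by at most $3\mu$. By Lemma~\ref{lem:packing},
\begin{equation}\label{eq:final}
3\mu>\frac1{80N^2Q},
\end{equation}
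where $Q$ is given by Proposition~\ref{prop:growth} for $S'$. Taking $Q=\exp(C\cL(N))$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:manifolds}]
Every nontrivial element of $\Gamma$ is loxodromic or parabolic. If the volume is finite, the stabilizer of a parabolic fixed point acts on a horosphere as a crystallographic group of dimension $n-1$. By Bieberbach's theorem, the rotational part of each of its elements has finite order and is conjugate to a matrix in $\mathrm{GL}_{n-1}(\Z)$; see \cite[Chapters~7 and~12]{Rat} for these facts. The eigenvalues of a parabolic element are thus roots of unity whose orders $d$ satisfy $\sqrt{d/2}\leq\varphi(d)\leq n$. Under either hypothesis of the theorem, then, every nontrivial element of $\Gamma$ is $2n^2$-admissible.

Now argue as in the previous proof. For any $g\in S\setminus\{1\}$, the restriction of $g^2$ to $U$ lies in $S'$. It is $2n^2$-admissible, because $g$ acts on $U^\perp$ through a compact group. Hence \eqref{eq:final} holds with $Q=n^C$.
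\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:volume}]
We may assume that the volume is finite and, at the cost of a factor of $2$, that the orbifold is orientable. Let $v(r)$ be the volume of a ball of radius $r$ in $\Hy^n$, and put $\eta=\min\{\mu_n/10,1\}$. An inequality of Gelander from \cite{BGLS}, in the form recorded in \cite[\S5]{Bel}, says that the volume is at least $2v(\eta/4)^2/v(5\eta/4)$. This quantity is at least $(\eta/Cn)^n$, and Theorem~\ref{thm:general} completes the proof.
\end{proof}

\end{document}
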